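\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\Fe}{\mathcal{F}}
\newcommand{\Du}{\mathcal{D}}

\title{Digit polynomials of logarithmic degree, the M\"obius function and almost primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the M\"obius function is orthogonal to $e(P/r)$ for every modulus $r$ and every integer polynomial $P$ of degree at most $c\log N$ in the $N$ digits of an integer. In degree $o(\log N)$ we obtain an asymptotic formula for these functions on the products of $j$ primes, for each $j\geq 2$. For arbitrary real coefficients we prove orthogonality up to degree $c\sqrt{\log N}$. The main step is an estimate for sums of type II which assumes nothing about the shape of the polynomial.
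\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One of the problems left by Gelfond in \cite{Ge} concerns the distribution in residue classes of the sum of digits of the primes. Mauduit and Rivat \cite{MR1} solved it by estimating sums of type I and II. Kalai then proposed to replace the sum of digits by any polynomial of small degree. If $\epsilon_i(n)$ denotes the $i$-th binary digit of $n$, he asked whether
\[
\sum_{n<2^N}\mu(n)(-1)^{P(\epsilon_0(n),\ldots,\epsilon_{N-1}(n))}=o(2^N)
\]
whenever the degree of $P$ is bounded by a power of $\log N$. A recent account is given in \cite{KKV}.

Degree one is settled by the work of Green \cite{Gr} and Bourgain \cite{Bo2}. In higher degree the literature deals with particular polynomials. The Rudin--Shapiro sequence was treated by Tao (see \cite{KKV}) and by Mauduit and Rivat \cite{MR2}, the count of a fixed block by Hanna \cite{Ha1}, and automatic sequences by M\"ullner \cite{Mu}. Kalai, Kumar and Volk \cite{KKV} handle polynomials computed with at most $\varepsilon N$ multiplication gates. In \cite{Ha2}, Hanna lets the degree grow up to $c\log N$, for the polynomial $\sum_i\epsilon_i\cdots\epsilon_{i+d-1}$. These proofs rely on the locality of the monomials or on a small Fourier--Walsh norm, and they do not cover a general quadratic form.

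Here we treat all polynomials of logarithmic degree, for every modulus. Fix $q,r\geq2$, put $X=q^N$, and let $\epsilon_i(n)$ now be the digits in base $q$. We say that a real function $P$ has \emph{degree at most $d$} if it is a sum of functions, each depending on at most $d$ of the digits $\epsilon_0,\ldots,\epsilon_{N-1}$. It is \emph{integral} if these summands take integer values. Throughout, $d\geq1$, $N\geq3$ and $e(t)=\exp(2\pi it)$.

\begin{theorem}\label{mob}
There is $C=C(q,r)$ such that, for every integral $P$ of degree at most $d$ and every $x<X$,
\[
\sum_{n\leq x}\mu(n)\,e\Big(\frac{P(n)}{r}\Big)\ll X\,\frac{C^d(\log N)^3}{N}.
\]
In particular the sum is $o(X)$ uniformly for $d\leq c\log N$, if $c<1/\log C$.
\end{theorem}

\begin{theorem}\label{almost}
Let $j\geq2$ and let $E_j$ be the set of products of $j$ distinct primes below $X$. For every integral $P$ of degree at most $d$,
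\[
\frac1{|E_j|}\sum_{n\in E_j}e\Big(\frac{P(n)}{r}\Big)
=\frac{qr}{\varphi(qr)X}\sum_{\substack{n<X\\(n,qr)=1}}e\Big(\frac{P(n)}{r}\Big)
+O\Big(\frac{d+\log\log N}{\log N}\Big).
\]
\end{theorem}

\begin{remark}
Thus, in degree $o(\log N)$, the distribution of $P \bmod r$ on the products of two primes is asymptotically the same as on the integers prime to $qr$. For example, one may take $q=2$, $r=6$, and let $P(n)$ count the $d$-term arithmetic progressions among the positions of the ones of $n$.
\end{remark}

Both theorems come from the following estimate.

\begin{theorem}\label{II}
There is $C=C(q,r)$ with the following property. Let $\lambda\geq\log N$ and
\[
z=\exp(C^d\lambda),\qquad y=\exp\big(N/(C^d\lambda^2)\big).
\]
Let $|a(m)|,|b(n)|\leq1$. Suppose that $a(m)=0$ unless $m\leq y$, $(m,qr)=1$ and $m$ has a prime factor exceeding $z$. Suppose that $|\sum_{n\in\mathcal A}b(n)|\leq X^{19/20}$ for every arithmetic progression $\mathcal A\subset[1,X]$ whose difference has the same prime factors as $qr$. Then, for every integral $P$ of degree at most $d$ and every $x<X$,
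\[
\sum_{mn\leq x}a(m)b(n)\,e\Big(\frac{P(mn)}{r}\Big)\ll Xe^{-\lambda}.
\]
\end{theorem}

At the price of a smaller degree, we can allow arbitrary real coefficients. This includes a twist by $e(\vartheta n)$.

\begin{theorem}\label{real}
There is $c>0$ such that, for every real $P$ of degree at most $c\sqrt{\log N}$ and every $x<X$,
\[
\sum_{n\leq x}\mu(n)e(P(n))\ll X\exp\big(-\sqrt{\log N}\big).
\]
\end{theorem}

Theorems \ref{mob}, \ref{almost} and \ref{real} use the zero-free half-plane of \cite{OAI}, whereas Theorem \ref{II} uses no information on $L$-functions. We do not reach the primes themselves, nor higher powers of $\log N$. These limits are discussed in Section \ref{limits}.

\section{Notation}

Implied constants depend at most on $q$, $r$ and, in Theorem \ref{almost}, on $j$. We may assume that $N$ is large. We write $\E$ for an average, $\|t\|$ for the distance to $\Z$, and $\widehat G(\theta)=\sum_nG(n)e(-n\theta)$.

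By \cite{OAI}, no Dirichlet $L$-function vanishes in $\Re s>7/8$. The theorem of Baker and Harman \cite{BH} and the explicit formula then give, for $x\leq X$, $Q\leq X$ and $(a,Q)=1$,
\begin{equation}\label{input}
\sup_\theta\Big|\sum_{n\leq x}\mu(n)e(n\theta)\Big|\ll x^{19/20},\qquad
\sum_{\substack{n\leq x\\ n\equiv a\bmod Q}}\Lambda(n)=\frac{x}{\varphi(Q)}+O(X^{19/20}).
\end{equation}

A \emph{measure} is a finitely supported probability measure on the nonnegative integers. We put $\nu*\psi(n)=\sum_h\nu(h)\psi(n+h)$, and $\nu*\nu'$ is the law of the sum. Given $Y$, the symbol $\E_n$ denotes the average over $1\leq n\leq Y$. If $|\psi|\leq1$ and $\nu$ is supported in $[0,\varepsilon Y]$, then
\begin{equation}\label{planch}
\E_n|\nu*\psi(n)|^2=\frac1Y\int_0^1|\widehat{\psi1_{[1,Y]}}(\theta)|^2\,|\widehat\nu(\theta)|^2\,d\theta+O(\varepsilon).
\end{equation}
Let $\bnu=(\nu_1,\ldots,\nu_j)$ be a list of measures, and let $h_i^0,h_i^1$ be independent with law $\nu_i$. With $\mathcal C$ denoting conjugation, put
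\[
\Delta_h\psi(n)=\prod_{\omega\in\{0,1\}^j}\mathcal C^{|\omega|}\psi(n+h_1^{\omega_1}+\cdots+h_j^{\omega_j}),\qquad U(\psi;\bnu)=\E_n\E_h\Delta_h\psi(n).
\]
The quantity $U$ is symmetric in the measures, which we call its \emph{directions}, and
\begin{equation}\label{square}
U(\psi;\nu,\bnu)=\E_h\E_n|\nu*\Delta_h\psi(n)|^2 .
\end{equation}
For $j\geq1$ and fixed $n$ we use two standard properties of box norms \cite[Appendix B]{GT}.
\begin{itemize}
\item[(B1)] The map $\psi\mapsto(\E_h\Delta_h\psi(n))^{1/2^j}$ is a seminorm.
\item[(B2)] This seminorm bounds $|\E\,\psi(n+h_1+\cdots+h_j)\prod_ig_i(h_1,\ldots,h_j)|$, whenever $|g_i|\leq1$ and $g_i$ does not depend on $h_i$.
\end{itemize}

In Sections \ref{prepI}, \ref{typeI}, \ref{typeII} and \ref{end}, $P$ is integral and $f=e(P/r)$. Replacing $(P,r)$ by $(qP,qr)$, we assume that $q\mid r$. We also assume that $z\leq y$, since otherwise Theorem \ref{II} is empty. Put
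\begin{gather*}
k=d+1,\qquad D=2d,\qquad \rho=\tfrac14(r2^{r-1})^{-D},\qquad B=\lceil C_0^d\lambda\rceil,\qquad \eta=q^{-B/2},\\
T=\Big\lceil\frac{4B\log q}{\rho}\Big\rceil,\qquad L=4T+1,\qquad S=\Big\lceil\frac{\log 2y}{B\log q}\Big\rceil,\qquad Z=q^{BST}.
\end{gather*}
We take $C_0$ large in terms of $q,r$, and then $C$ large in terms of $C_0$. Since $\log Z\ll T\log y$, this ensures that
\begin{equation}\label{param}
N2^kr^{D(k+1)}\leq q^{B/4},\quad q^B\leq z,\quad \eta^{8^{-k}}\leq e^{-5\lambda},\quad (2y)^{10}\leq Z,\quad Z^{2(k+3)L}\leq X^{1/100}.
\end{equation}

\section{Overview of the proof}

Theorem \ref{II} amounts to showing that $F(n)=\E_m\,a(m)f(mn)$ is close to its averages along long progressions. A term of $P$ cannot meet $d+1$ disjoint sets of digits. Hence the $L^2$ norm of $F$ is controlled by a box norm with $d+1$ directions, each of which moves only a few groups of digits. This idea comes from communication complexity \cite{BNS,HG}. We choose each direction to move one group near the bottom of the expansion and one near the top, and call it a \emph{window}.

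We then remove the directions one by one, using two operations.
\begin{enumerate}
\item A window can be replaced by a long progression. Indeed, an average of $f$ over a window does not see residues modulo $m$. It is therefore invariant under shifts that are sparse in the digits of $mn$ but dense in those of $n$. Averaging over $m$ turns these shifts into a progression. By (B1), this costs only one squaring, however many other directions are present.
\item Two long progressions can be replaced by one window. They detect Fourier coefficients. The large Fourier coefficients of a polynomial modulo $r$ occur at frequencies to which most windows are insensitive.
\end{enumerate}
Removing a direction thus multiplies the exponent by a constant, which is why we reach degree $c\log N$. The scheme is related to concatenation \cite{TZ} and to degree lowering \cite{PP}.

Section \ref{prepI} contains a lemma on carries and an exponential sum estimate, which give the sums of type I in Section \ref{typeI}. Windows are introduced in Section \ref{prepII}, and Theorem \ref{II} is proved in Section \ref{typeII}. We deduce Theorems \ref{mob} and \ref{almost} in Section \ref{end}. Section \ref{secreal} treats real coefficients.

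\section{Preparation for the sums of type I}\label{prepI}

Let $R$ be a power of $q$. We write an integer $0\leq a<R^J$ as $\sum_{j<J}a_jR^j$ with $0\leq a_j<R$, and call the $a_j$ its \emph{blocks}.

\begin{lemma}\label{carry}
Let $\Phi(a)$ be a product of at most $2^k$ factors $f(x+uq^\alpha a)^{\pm1}$, where $x,\alpha\geq0$ and $1\leq u\leq u_0$ may vary with the factor. There are sets $\mathcal E_j$ with $|\mathcal E_j|\leq2^ku_0$, and a sum $P'$ of integer-valued functions of at most $D$ blocks each, such that $\Phi(a)=e(P'(a)/r)$ whenever $a_j\notin\mathcal E_j$ for all $j$.
\end{lemma}

\begin{proof}
Consider one factor. The digits below position $\alpha$ do not move, so we may suppose that $\alpha=0$. Let $x_j$ be the digits of $x$ in base $R$. The carries in $x+ua$ are $c_0=0$ and $c_{j+1}=\lfloor(x_j+ua_j+c_j)/R\rfloor\leq u$. The $j$-th digit of $x+ua$ in base $R$ is determined by $(a_j,c_j)$ if $j<J$, and by $c_J$ otherwise.

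As $a_j$ varies, the intervals $(x_j+ua_j,\,x_j+ua_j+u]$ are disjoint and lie in $(0,(u+1)R)$. At most $u$ of them contain a multiple of $R$. For the other values of $a_j$ we have $c_{j+1}=\lfloor(x_j+ua_j)/R\rfloor$. Every digit is then a function of at most two blocks.
\end{proof}

Put $\Fe_R(\theta)=|\E_{0\leq b<R}\,e(b\theta)|^2$ and $\tau(\theta)=\sum_{j<J}(1-\Fe_R(R^j\theta))$. The next lemma adapts to blocks an argument of Bourgain \cite{Bo1}; see also \cite{GRS}.

\begin{lemma}\label{bourgain}
If $P'$ is a sum of integer-valued functions of at most $D$ blocks each, then
\[
\big|\E_{a<R^J}\,e(P'(a)/r+\theta a)\big|\leq\exp(-\rho\,\tau(r^D\theta)).
\]
\end{lemma}

\begin{proof}
For $\beta\in\mathbb R^J$, let $\Sigma_D(\beta)$ be the maximum of $|\E_{v\in\{0,1\}^J}e(P''(v)/r+\beta\cdot v)|$ over the multilinear integer polynomials $P''$ of degree at most $D$. Expand the $r$-th power of this average with independent copies $v^{(1)},\ldots,v^{(r)}$. Condition on the set $A$ of coordinates at which all copies agree, and on all values outside $A$. The common values on $A$ are uniform. As a polynomial in them, $\sum_iP''(v^{(i)})$ has all its coefficients of degree $D$ divisible by $r$. Hence $\Sigma_D(\beta)^r\leq\E_A\Sigma_{D-1}(r\beta1_A)$, where $A$ contains each coordinate independently with probability $2^{1-r}$. By iteration and Jensen's inequality,
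\[
\Sigma_D(\beta)^{r^D}\leq\prod_{j<J}\Big(1-2^{(1-r)D}\big(1-|\cos\pi r^D\beta_j|\big)\Big).
\]
Now draw independent uniform blocks $a_j^0,a_j^1$ and take $a_j=a_j^{v_j}$. Then $P'$ becomes an integer polynomial in $v$ of degree at most $D$, and $\beta_j=\theta R^j(a_j^1-a_j^0)$. Since $1-|\cos\pi t|\geq(1-\cos2\pi t)/4$, the mean of $1-|\cos\pi r^D\beta_j|$ is at least $(1-\Fe_R(R^jr^D\theta))/4$. Another use of Jensen's inequality concludes the proof.
\end{proof}

\section{Sums of type I}\label{typeI}

\begin{proposition}\label{I}
Let $\Phi$ be as in Lemma \ref{carry}, with $u_0=r^{Dk}$. If $m\leq2y$, $(m,r)=1$ and $0\leq c<m$, then
\[
\E_{0\leq w<Z}\,\Phi(mw+c)=\E_{0\leq a<mZ}\,\Phi(a)+O(\eta).
\]
\end{proposition}

\begin{proof}
Cut $[0,mZ)$ into $m$ intervals of length $Z$. A translate of $\Phi$ has the same form, so it suffices to prove, for every $c$, that
\begin{equation}\label{class}
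\frac mZ\sum_{a<Z,\ a\equiv c\bmod m}\Phi(a)=\E_{a<Z}\Phi(a)+O(\eta).
\end{equation}
Apply Lemma \ref{carry} with $R=q^B$ and $J=ST$, and note that $R^S\geq m$. There are at least $S$ blocks on one side of any given block, and $(m,q)=1$. Hence at most $2Z/(mR)$ integers $a<Z$ of the class $c$ have a prescribed block $a_j$. Replacing $\Phi$ by $e(P'/r)$ thus changes both sides of \eqref{class} by $O(N2^kr^{Dk}/R)=O(\eta)$.

Detect the congruence with additive characters and apply Lemma \ref{bourgain}. Since $r$ is invertible modulo $m$, it remains to bound $\sum_{\theta\neq0}e^{-\rho\tau(\theta)}$, where $\theta$ runs over $\frac1m\Z/\Z$.

Divide the blocks into $T$ groups of $S$ consecutive blocks, and write $\tau=\sum_s\tau_s$ accordingly. For $\theta\neq0$, the product of $\Fe_R(R^j\theta)$ over a group equals $\Fe_{R^S}(\theta')$ with $\|\theta'\|\geq1/m$. It is at most $1/4$, so $\tau_s(\theta)\geq3/4$. Since $\rho T/2\geq2\log R$, the arithmetic-geometric mean inequality gives
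\[
e^{-\rho\tau(\theta)}\leq e^{-3\rho T/8}\,\E_s\,e^{-\rho T\tau_s(\theta)/2}\leq R^{-1}\,\E_s\,R^{-2\tau_s(\theta)}.
\]
By convexity, $R^{-2(1-t)}\leq t+R^{-2}$ on $[0,1]$. With $j$ and $I$ ranging over the elements and subsets of the $s$-th group, we obtain
\[
\sum_\theta R^{-2\tau_s(\theta)}\leq\sum_IR^{-2|I|}\sum_\theta\prod_{j\notin I}\Fe_R(R^j\theta).
\]
Take two independent integers below $R^S$, with zero blocks in the positions $I$ and uniform blocks elsewhere. The inner sum is $m$ times the probability that they are congruent modulo $m$. A residue class has at most $2R^S/m$ elements below $R^S$, so the inner sum is at most $2R^{|I|}$. The total is at most $2(1+1/R)^S\ll1$. Therefore $\sum_{\theta\neq0}e^{-\rho\tau(\theta)}\ll1/R\leq\eta$.
\end{proof}

\section{Preparation for the sums of type II}\label{prepII}

In this section $Z$ may be any large power of $q$, and $P$ may be real. Let $k=d+1$ and $Y\leq X$. Define $\kappa$ by $Z^{\kappa+1}\leq Y<Z^{\kappa+2}$, and assume that $\kappa\geq6k$.

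\begin{lemma}\label{cyl}
Let $1\leq m\leq Z$, $t\geq0$ and $|\psi|\leq1$. For $0\leq i<k$, let $\nu_i$ be a measure supported on integers $h$ such that $mh=aZ^{3i}+bZ^{\kappa-3i-3}$ with $0\leq a,b<Z^2$. Then
\[
|\E_n\psi(n)e(P(mn+t))|\leq U(\psi;\nu_0,\ldots,\nu_{k-1})^{1/2^k}+O(k/Z).
\]
\end{lemma}

\begin{proof}
Replace $n$ by $n+\sum_ih_i$, with $h_i$ of law $\nu_i$. This costs $O(k/Z)$. For $2\leq l<\kappa$, the number of $n\leq Y$ for which the $l$-th digit of $mn+t$ in base $Z$ equals $Z-1$ is at most $(mY/Z^{l+1}+2)(Z^l/m+1)\ll Y/Z$. Discard these $n$ for $l=3i+2$ and $l=\kappa-3i-1$.

For the remaining $n$, adding $mh_i$ affects only two triples of digits in base $Z$, and these $2k$ triples are disjoint. Each summand of $P$ therefore depends on at most $d<k$ of the $h_i$. We conclude by (B2) and H\"older's inequality.
\end{proof}

For $Q\geq1$ and $0\leq i<j<\kappa$, the \emph{window} $W=W(Q,i,j)$ is the law of $Q(wZ^i+w'Z^j)$, where $w,w'$ are independent and uniform in $[0,Z)$. For a prime $p\nmid q$, we attach to $W$ the law $V_p$ of the integer
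\[
Q\,\frac{aZ^i+bZ^j}{p},
\]
where $b$ is uniform in $[0,p)$ and $a\in[0,p)$ satisfies $a\equiv-bZ^{j-i}\bmod p$.

\begin{lemma}\label{bias}
Let $K$ be a measure supported on the multiples of $QZ^i$ in $[0,Z^{j+1/4}]$. For every real $\theta$, either $|\widehat K(\theta)|\geq1/2$, or $\widehat V_p(\theta)\widehat W(\theta)\ll Z^{-1/2}$ for all but $O(N)$ primes $p$.
\end{lemma}

\begin{proof}
Write $\theta QZ^i=A_1+\varepsilon_1$ and $\theta QZ^j=A_2+\varepsilon_2$, where $A_1,A_2$ are the nearest integers. We may assume that $|\varepsilon_1|,|\varepsilon_2|\leq Z^{-1/2}$, since otherwise $|\widehat W(\theta)|\leq Z^{-1/2}$. Put $A=A_2-A_1Z^{j-i}=\varepsilon_1Z^{j-i}-\varepsilon_2$. Then
\[
\widehat V_p(\theta)=\E_b\,e(-bA/p)+O(Z^{-1/2})=1_{p\mid A}+O(Z^{-1/2}).
\]
If $A\neq0$, it has $O(N)$ prime factors, because $|A|\leq X$. If $A=0$, then $|\varepsilon_1|\leq Z^{i-j-1/2}$. In that case $\|\theta h\|\leq Z^{-1/4}$ on the support of $K$.
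\end{proof}

\section{Sums of type II}\label{typeII}

We prove Theorem \ref{II}, and may assume that $x\geq Xe^{-3\lambda}$. Cut the range of $m$ into $O(Ne^{2\lambda})$ intervals $(M,M']$ with integer endpoints, $M\leq y$ and $M'\leq(1+e^{-2\lambda})M$. On each of them, replace the condition $mn\leq x$ by $n\leq Y=\lfloor x/M'\rfloor$. The total error is $O(XNe^{-2\lambda})$.

Fix one interval, set $a(m)=0$ outside it, and let
\[
F(n)=\E_{M<m\leq2M}\,a(m)f(mn).
\]
It suffices to show that
\begin{equation}\label{goal}
\E_n\,b(n)F(n)\ll e^{-5\lambda}.
\end{equation}

We have $Y\geq X^{99/100}$, and we define $\kappa$ as in Section \ref{prepII}. For $1\leq t\leq k+1$, let $K_t$ be the uniform measure on the progression
\[
\{r^{Dt}Z^{tL}a:\ 0\leq a<Z^{\kappa-2tL}\}.
\]
We say that $W(Q,i,j)$ has \emph{level $t$} if $Q\mid r^{Dt}$, $i\leq tL$ and $j\geq\kappa-tL$. It then has every higher level too. All these measures, and the attached $V_p$, are supported in $[0,\eta Y]$. Put
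\[
\phi=\tfrac12(F-K_{k+1}*F).
\]
This is an average $\E_\xi F_\xi$ of functions $F_\xi(n)=c_\xi f(m_\xi n+t_\xi)$. Here $|c_\xi|\leq1$, $m_\xi$ is uniform in $(M,2M]$, and $c_\xi=0$ when $a(m_\xi)=0$. We shall show that $\phi$ is small.

\begin{lemma}\label{expand}
If $W$ is a window of level $t\leq k$ and $\bnu$ is a list of fewer than $k$ measures, then
\[
U(\phi;W,\bnu)^2\ll U(\phi;K_t,\bnu)+\eta .
\]
\end{lemma}

\begin{proof}
Let $w,w'$ be independent with law $W$. Then
\[
U(\phi;W,\bnu)=\E_n\E_{w,w'}\E_h\,\Delta_h\big(\phi(\cdot+w)\overline{\phi(\cdot+w')}\big)(n).
\]
The map $\psi\mapsto\Re\,\E_h\Delta_h\psi(n)$ is convex. This follows from (B1), or from linearity when $\bnu$ is empty. Expanding only the first $\phi$, we obtain
\begin{equation}\label{convex}
U(\phi;W,\bnu)\leq\E_\xi\E_h\big|\E_n\,G(n)\,\overline{W*\Delta_h\phi(n)}\big|,\qquad G=W*\Delta_hF_\xi .
\end{equation}

Suppose that $a(m)\neq0$, where $m=m_\xi$, and let $p=p(m)>z$ be the largest prime factor of $m$. Write $W=W(Q,i,j)$. For $u$ in the support of $V_p$ we have $mu=Q(cZ^i+c'Z^j)$ with $0\leq c,c'<m$. Thus $G(n+u)$ is, up to a constant of modulus at most $1$, the average over $0\leq v,v'<Z$ of a product of at most $2^k$ factors
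\[
f\big(x_\omega+QZ^i(mv+c)+QZ^j(mv'+c')\big)^{\pm1},
\]
where the $x_\omega$ do not depend on $u$. Proposition \ref{I}, applied in $v$ and then in $v'$, gives $G(n+u)=G(n)+O(\eta)$.

In \eqref{convex}, replace $n$ by $n+u$ and average over $u$. The Cauchy--Schwarz inequality yields
\[
U(\phi;W,\bnu)^2\ll\E_h\E_m\,1_{a(m)\neq0}\,\E_n|V_{p(m)}*W*\Delta_h\phi(n)|^2+\eta .
\]
A prime $p>z$ divides a proportion $O(1/z)$ of the integers $m\in(M,2M]$. Lemma \ref{bias} therefore gives, for every $\theta$,
\[
\E_m\,1_{a(m)\neq0}\,|\widehat V_{p(m)}(\theta)\widehat W(\theta)|^2\ll|\widehat K_t(\theta)|^2+N/z+Z^{-1}.
\]
We conclude by \eqref{planch} and \eqref{square}.
\end{proof}

\begin{lemma}\label{merge}
Let $t<k$ and let $\bnu$ be a list of fewer than $k$ measures. There is a window $W$ of level $t+1$ such that
\[
U(\phi;K_t,K_t,\bnu)\ll U(\phi;W,\bnu)+\eta .
\]
\end{lemma}

\begin{proof}
Put $J=\kappa-2tL$ and $A=Z^J$. Fix $h$ and $n$, and regard
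\[
\Psi(a)=\Delta_h\phi(n+r^{Dt}Z^{tL}a)\qquad(0\leq a<2A)
\]
as a function on $\Z/2A\Z$. Let $\gamma(\theta)=\E_{a<2A}\Psi(a)e(-\theta a)$ be its Fourier coefficients, so that $\sum|\gamma(\theta)|^2\leq1$.

The contribution of $(h,n)$ to $U(\phi;K_t,K_t,\bnu)$ is $A^{-4}$ times the sum of the fourth powers of the singular values of $(\Psi(a+a'))_{a,a'<A}$. This is a submatrix of the corresponding matrix on $\Z/2A\Z$, whose singular values are $2A|\gamma(\theta)|$. The contribution is thus at most $16\sum|\gamma(\theta)|^4$.

The function $\Psi$ is an average, with coefficients of modulus at most $1$, of products as in Lemma \ref{carry} with $u_0=2yr^{Dk}$. Apply Lemmas \ref{carry} and \ref{bourgain} with $R=Z$ to both halves of $[0,2A)$. We find that $\gamma(\theta)\ll\eta$ unless $\tau(r^D\theta)\leq T$.

Choose $i$ uniformly in $[0,4T)$ and $j$ uniformly in $[J-L,J-1)$. If $\tau(r^D\theta)\leq T$, then
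\[
\E_{i,j}\,\Fe_Z(Z^ir^D\theta)\Fe_Z(Z^jr^D\theta)\geq1-\tfrac14-\tfrac14 .
\]
By Parseval's identity,
\[
\sum_\theta|\gamma(\theta)|^4\leq2\,\E_{i,j}\,\E_{a<2A}\big|\E_{w,w'<Z}\Psi\big(a+r^D(wZ^i+w'Z^j)\big)\big|^2+O(\eta).
\]
The addition is modulo $2A$, but it wraps around for only a proportion $O(r^D/Z)$ of the values of $a$. After averaging over $h$ and $n$, the right-hand side becomes $2\,\E_{i,j}U(\phi;W_{i,j},\bnu)+O(\eta)$, where $W_{i,j}=W(r^{D(t+1)},tL+i,tL+j)$. These windows have level $t+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{II}]
For $1\leq j\leq k$, let $u_j$ be the maximum of $U(\phi;W_1,\ldots,W_j)$ over windows of level $k-j+1$. Two applications of Lemma \ref{expand} and one of Lemma \ref{merge} give
\[
u_j^4\ll u_{j-1}+\eta\qquad(2\leq j\leq k).
\]
The measures $K_k*K_{k+1}$ and $K_k$ differ by $O(r^DZ^{-L})$ in total variation, so $K_k*\phi\ll\eta$. Lemma \ref{expand} then gives $u_1^2\ll\eta$. By induction $u_k\ll\eta^{2/4^k}$, with a constant independent of $k$.

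Apply Lemma \ref{cyl} to each $F_\xi$, using the windows $W(1,3i,\kappa-3i-3)$, which have level $1$. We obtain
\[
\E_n|\phi(n)|^2=\E_\xi\E_n\,\phi(n)\overline{F_\xi(n)}\ll u_k^{1/2^k}+\eta\ll\eta^{2/8^k}\leq e^{-10\lambda}.
\]
We may therefore replace $F$ by $K_{k+1}*F$ in \eqref{goal}, and then move the convolution onto $b1_{[1,Y]}$. By \eqref{param}, the progression supporting $K_{k+1}$ has at least $X^{98/100}$ terms. Its difference has the same prime factors as $r$. The hypothesis on $b$ now gives $\E_n\,b(n)\,K_{k+1}*F(n)\ll X^{-3/100}$, which proves \eqref{goal}.
\end{proof}

\section{Completion of the estimates}\label{end}

\begin{proof}[Proof of Theorem \ref{mob}]
Take $\lambda=2\log N$ in Theorem \ref{II}. Then $\log z/\log y\asymp C^{2d}(\log N)^3/N$. We prove the bound $X\log z/\log y$, and so may assume that $z^{10}\leq y$.

The fundamental lemma of the sieve \cite[Lemma 6.3]{IK} provides weights $\beta_m$, supported on the squarefree $m\leq y$ with all prime factors in $(z,y^{1/10}]$, such that
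\[
\beta_1=1,\qquad|\beta_m|\leq1,\qquad\sum_{m\mid n}\beta_m\geq0,\qquad\sum_m\frac{\beta_m}m\ll\frac{\log z}{\log y}.
\]
We write
\[
\sum_{n\leq x}\mu(n)f(n)=\sum_{n\leq x}\mu(n)f(n)\sum_{m\mid n}\beta_m-\sum_{\substack{mn\leq x\\ m>1}}\beta_m\,\mu(mn)f(mn).
\]
By positivity, the first sum on the right is $O(X\log z/\log y+y)$. In the second, replacing $\mu(mn)$ by $\mu(m)\mu(n)$ costs $O(XN/z)$. By \eqref{input}, Theorem \ref{II} applies with $b$ a constant multiple of $\mu$, and bounds what remains by $O(X/N^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{almost}]
We may assume that $\varepsilon=(d+\log\log N)/\log N$ is small. Take $\lambda=3\log N$, and let $\mathcal M$ be the set of products of $j-1$ distinct primes in $(z,y^{1/j}]$. The theorems of Mertens and Landau give
\[
\sum_{m\in\mathcal M}\frac1m=(1+O(\varepsilon))\frac{(\log N)^{j-1}}{(j-1)!}=(1+O(\varepsilon))\,|E_j|\,\frac{\log X}X .
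\]
The integers $mp<X$ with $m\in\mathcal M$ and $p>y$ are distinct elements of $E_j$. By the prime number theorem, they make up all but a proportion $O(\varepsilon)$ of $E_j$. All but a proportion $O(\varepsilon)$ of them have $\log p=(1+O(\varepsilon))\log X$. Hence
\[
\sum_{n\in E_j}f(n)=\frac1{\log X}\sum_{m\in\mathcal M}\sum_{n<X/m}\Lambda(n)f(mn)+O(\varepsilon|E_j|).
\]
Put $\Lambda_0(n)=\frac r{\varphi(r)}1_{(n,r)=1}$. By \eqref{input}, Theorem \ref{II} applies with $b$ a constant multiple of $(\Lambda-\Lambda_0)/N$. It allows us to replace $\Lambda(n)$ by $\Lambda_0(n)=\Lambda_0(mn)$.

On $[0,X)$, the function $\Lambda_0f$ is a bounded linear combination of the functions $e((P(n)+an)/r)$, and $P(n)+an$ is integral of degree at most $d$. Proposition \ref{I}, applied on consecutive intervals of length $mZ$, gives
\[
\sum_{n<X/m}\Lambda_0(mn)f(mn)=\frac1m\sum_{n<X}\Lambda_0(n)f(n)+O\Big(\frac{\eta X}m\Big).
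\]
Summing over $m$ completes the proof.
\end{proof}

\section{Real coefficients}\label{secreal}

Lemma \ref{bourgain} is false for real $P$, since $P(n)$ can be any polynomial in $n$ of degree $d$. We proceed instead by giving each window its own prime factor, which reduces Theorem \ref{real} to a bound for a Gowers norm on $\Z$. For a fixed order, the Gowers uniformity of $\mu$ is due to Green, Tao and Ziegler (see \cite{GTZ}). We need a growing order, and prove the required estimate directly.

We use typical factorizations and Ramar\'e's identity, as in \cite{MaRa}. Let $k=d+1$ and $\Gamma=\exp(2\sqrt{\log N})$. For $1\leq i<2k$, put
\[
\log z_i=\Gamma^{2i-1}\log N,\qquad\log y_i=\Gamma^{2i}\log N.
\]
Taking $c$ small, we have $\Gamma\log y_{2k-1}\leq N^{1/4}$, and $\Gamma$ exceeds the $k$-th power of any prescribed absolute constant. Let $\omega_i(n)$ count the prime factors of $n$ in $(z_i,y_i]$, and put
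\[
g_i(n)=\mu(n)\prod_{l\leq i}\frac1{1+\omega_l(n)}\prod_{i<l<2k}1_{\omega_l(n)\geq1}.
\]
The sieve gives $\sum_{n<X}|\mu(n)-g_0(n)|\ll kX/\Gamma$, so it is enough to treat $g_0$.

\begin{lemma}\label{peel}
Let $j\geq1$, $i+j<2k$, $X^{1/2}\leq x\leq X$, $z_{i+1}^{-1/2}\leq\delta\leq1/N$ and $|F|\leq1$. Suppose that $|\sum_{n\leq x}g_i(n)F(n)|\geq\delta x$. Then there are $M_l\in[z_{i+l},y_{i+l}]$ and an integer $Y$, with $x/2\leq YM_1\cdots M_j\leq x$, such that
\[
\sum_{M_l<p_l\leq2M_l\ (1\leq l\leq j)}\Big|\sum_{n\leq Y}g_{i+j}(n)F(p_1\cdots p_jn)\Big|\geq\delta^{5j}x .
\]
\end{lemma}

\begin{proof}
We have $g_i(n)=(-1)^j\sum g_{i+j}(n')$, summed over $n=p_1\cdots p_jn'$ with $p_l\in(z_{i+l},y_{i+l}]$, unless $n$ is divisible by the square of such a prime. There are $O(\delta^2x)$ exceptions. For every $n$, the absolute values of the terms add up to at most $1$. Cut the range of each $p_l$ into at most $\delta^{-3}$ intervals $(M_l,(1+\delta^2)M_l]$. Replacing $n\leq x$ by $n'\leq x/\prod_l((1+\delta^2)M_l)$ costs $O(j\delta^2x)$, and we conclude by the pigeonhole principle.
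\end{proof}

For finitely supported $G$ and $v\in\Z^j$, write $\partial_vG(n)=\prod_{\omega\in\{0,1\}^j}\mathcal C^{|\omega|}G(n+\omega\cdot v)$ and $[G]_j=\sum_{n,v}\partial_vG(n)\geq0$.

\begin{lemma}\label{lower}
There is an absolute constant $C_1$ with the following property. Let $s\geq2$, $X^{1/2}\leq x\leq X$, $\delta\leq1/N$ and $z_i\geq\delta^{-C_1^s}$. If $[g_{i-1}1_{[1,x]}]_{s+1}\geq\delta x^{s+2}$, then
\[
[g_i1_{[1,Y]}]_s\geq y_i^{-C_1^s}\,Y^{s+1}\qquad\text{for some }Y\in[x/(2y_i),x].
\]
\end{lemma}

\begin{proof}
Write $A\lesssim A'$ for $A\leq\delta^{-O(1)^s}A'$, and say that a function is bounded if its modulus is $\lesssim1$. For a real bounded $\Phi$ supported in $[1,x]$, let
\[
\Du_j\Phi(n)=x^{-j}\sum_{v\in\Z^j}\prod_{\omega\neq0}\Phi(n+\omega\cdot v).
\]
We use the following fact three times.

\smallskip
$(*)$ \emph{Let $1\leq j\leq s+1$, and let $A$ be bounded and supported in an interval of length $H$. Let $\Psi(n)$ be a product of at most $2^s$ factors $\Du_j\Phi(an+b)$ with $|a|H\lesssim x$. If $|\sum A\Psi|\gtrsim H$, then $[A]_j\gtrsim H^{j+1}$.}
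\smallskip

For $j=1$ this is clear, as $\Psi$ is a bounded constant. For $j\geq2$, replace $n$ by $n+n_1+\cdots+n_j$ and average over $n_l\in[0,H)$. In each factor replace $v_l$ by $v_l-an_l$. The new $v_l$ takes $\lesssim x$ values, and every value of $\Phi$ now omits one of the $n_l$. By (B2), $\sum_{n,v}\pi(v)\partial_vA(n)\gtrsim H$, where $\pi$ is a product of $j$ Fej\'er kernels. This $\pi$ is at most $H^{-j}$ times an average of characters $e(\theta\cdot v)$. The Gowers--Cauchy--Schwarz inequality gives $|\sum_{n,v}\partial_vA(n)e(\theta\cdot v)|\leq[A]_j$, and $(*)$ follows.

\smallskip
\emph{Step 1.} Let $G=g_{i-1}1_{[1,x]}$ and $F=\Du_{s+1}G$. Then $F$ is bounded and supported in $(-x,2x)$. From $\sum FG\geq\delta x$ we get $\sum F^2\gtrsim x$. Also
\[
F(n)=x^{-1}\sum_{|t|\leq x}G(n+t)\,\Du_s(\partial_tG)(n).
\]
By $(*)$, $\sum_t[F\,G(\cdot+t)]_s\gtrsim x^{s+2}$. Expanding the left-hand side, we can rewrite this as $\sum GF'\gtrsim x$, where
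\[
F'=x^{-2}\sum_{u,t}\Phi_{u,t}\,\Du_{s-1}(G\Phi_{u,t}),\qquad\Phi_{u,t}(n)=G(n+u)F(n+t)F(n+t+u).
\]
Only $u,t\ll x$ contribute, so $F'$ is bounded.

\smallskip
\emph{Step 2.} Lemma \ref{peel}, with $j=1$, gives $M$ and $Y$ such that $G'=g_i1_{[1,Y]}$ satisfies $|\sum_nG'(n)F'(pn)|\gtrsim Y$ for $\gtrsim M$ primes $p\in(M,2M]$. For these primes, $(*)$ and Fourier inversion give
\[
x^2Y^s\lesssim\sum_{u,t}[G'\,\Phi_{u,t}(p\,\cdot)]_{s-1}
=\sum_{v\in\Z^{s-1}}\int_0^1\widehat{\partial_vG'}(-p\psi)\,\widehat{\partial_{pv}G}(\psi)\,|\widehat{\partial_{pv}F}(\psi)|^2\,d\psi .
\]
By Parseval's identity, $\int|\widehat{\partial_{pv}G}\,\widehat{\partial_{pv}F}|\lesssim x$. Hence for $\gtrsim Y^{s-1}$ vectors $v$ there are $\gtrsim M$ primes $p$, with frequencies $\psi_p$, such that
\[
|\widehat{\partial_vG'}(p\psi_p)|\gtrsim Y,\qquad|\widehat{\partial_{pv}F}(\psi_p)|\gtrsim x .
\]
Fix such a $v$. By the large sieve, a $1/Y$-separated set on which $|\widehat{\partial_vG'}|\gtrsim Y$ has $\lesssim1$ points. Keeping $\gtrsim M$ of the primes, we may thus assume that $\|p\psi_p-\theta_v\|\leq1/Y$ for a single $\theta_v$ with $|\widehat{\partial_vG'}(\theta_v)|\gtrsim Y$.

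\smallskip
\emph{Step 3.} For suitable $\zeta_p$ of modulus $1$, we have $\sum_n\sum_p\zeta_pe(-\psi_pn)\,\partial_{pv}F(n)\gtrsim Mx$. Apply $(*)$ in the variable $p$, with $j=s+1$ and $\Psi(p)=\partial_{pv}F(n)$, and sum the result over $n\in(-x,2x)$. The sum over $n$ is geometric. We find $\gtrsim M^{s+2}$ cubes $p_\omega=p+\omega\cdot u$, $\omega\in\{0,1\}^{s+1}$, formed from our primes and satisfying
\[
\Big\|\sum_\omega(-1)^{|\omega|}\psi_{p_\omega}\Big\|\lesssim\frac1x .
\]
If $C_1$ is large, one of these cubes has all $u_l\neq0$. The derivative of order $s+1$ of $1/t$ has constant sign for $t>0$, so the integer
\[
\Omega=\Big(\prod_\omega p_\omega\Big)\sum_\omega\frac{(-1)^{|\omega|}}{p_\omega}
\]
is not zero. Multiply the previous inequality by $\prod p_\omega$ and use $\|p_\omega\psi_{p_\omega}-\theta_v\|\leq1/Y$. This gives $\|\Omega\theta_v\|\leq y_i^{O(1)^s}/Y$, with $|\Omega|\leq y_i^{O(1)^s}$.

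The frequencies with this property are covered by $y_i^{O(1)^s}$ intervals of length $1/(y_iY)$. On each of them, $\widehat{\partial_vG'}$ varies by $O(Y/y_i)$. By the pigeonhole principle there is a $\theta$, independent of $v$, such that
\[
y_i^{-O(1)^s}Y^{s+1}\leq\sum_v|\widehat{\partial_vG'}(\theta)|^2=\sum_{u\in\Z}e(u\theta)\,[\partial_uG']_{s-1}\leq[G']_s.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
Suppose that $|\sum_{n\leq x}g_0(n)e(P(n))|\geq X/N$. Apply Lemma \ref{peel} with $i=0$, $j=k$ and $\delta=1/N$, and put $G=g_k1_{[1,Y]}$. Let $Z$ be the least power of $q$ exceeding $(2y_k)^k$, and let $W_l=W(1,3l-3,\kappa-3l)$ for $1\leq l\leq k$. Attach the measure $V_{p_l}$ to $W_l$. Lemma \ref{cyl} applies with $m=p_1\cdots p_k$ and the measures $V_{p_l}*W_l$. With H\"older's inequality, it gives
\[
\frac1{M_1\cdots M_k}\sum_{p_1,\ldots,p_k}U(G;V_{p_1}*W_1,\ldots,V_{p_k}*W_k)\geq N^{-O(k2^k)}.
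\]

Each prime occurs in only one direction. Let $K$ be uniform on the multiples of $Z^{3k}$ in $[0,Z^{\kappa-3k})$. By \eqref{planch}, \eqref{square} and Lemma \ref{bias}, summing over $p_l$ replaces the $l$-th direction by $K$. This costs a constant factor and an error $O(N/z_1+Z^{-1})$. Hence $U(G;K,\ldots,K)\geq N^{-O(k2^k)}$.

The difference of two samples of $K$ takes each value with probability at most $Z^{6k+2}/Y$. By the Cauchy--Schwarz inequality,
\[
U(G;K,\ldots,K)^2\leq Z^{O(k^2)}Y^{-k-2}\sum_{v\in\Z^k}\Big|\sum_n\partial_vG(n)\Big|^2=Z^{O(k^2)}Y^{-k-2}[G]_{k+1}.
\]
Thus $[G]_{k+1}\geq y_k^{-O(k^3)}Y^{k+2}$. Since $z_i=y_{i-1}^\Gamma$, we can apply Lemma \ref{lower} successively with $s=k,\ldots,2$. Put $g=g_{2k-1}$ and $y=y_{2k-1}$. For some $Y\geq X^{1/2}$ we reach $[g1_{[1,Y]}]_2\geq y^{-\Gamma}Y^3$, and so
\begin{equation}\label{last}
\sup_\theta\Big|\sum_{n\leq Y}g(n)e(n\theta)\Big|\geq Y\exp(-N^{1/4}).
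\end{equation}

Finally, $(1+\omega)^{-1}=\int_0^1t^\omega\,dt$. It follows that $g$ is the Dirichlet convolution of $\mu$ with a function that takes values in $[0,1]$ and is supported on the integers with no prime factor above $y$. Put $\sigma=1/\log y\geq N^{-1/4}$. By \eqref{input}, the left-hand side of \eqref{last} is
\[
\ll Y^{1-\sigma}\prod_{p\leq y}(1-p^{\sigma-1})^{-1}\ll Y^{1-\sigma}N^{O(1)}.
\]
This is a contradiction.
\end{proof}

\section{Limits of the method}\label{limits}

When $r$ has two distinct prime factors, the degree in Theorem \ref{mob} is at the limit of what is known in complexity theory. The correlation bounds of \cite{BNS,Bo1,GRS} stop at degree $O(\log N)$. We know of no explicit function that has been proved orthogonal to all polynomials modulo $6$ of a degree of larger order. For prime $r$, algebraic methods reach far higher degrees for functions such as majority \cite{CHLLTV}. Our argument loses a factor $8^d$ in the exponent and cannot exploit them. It does not settle Kalai's question for higher powers of $\log N$.

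For the particular polynomials of \cite{Ha2}, Hanna's theorem has a better saving, allows a larger constant in the degree and a real multiplier, and holds for $\Lambda$ as well. We do not obtain the case $j=1$ of Theorem \ref{almost}. A window must be longer than the multiplier $m$ by a factor $C^d$ for Proposition \ref{I} to hold, while Vaughan's identity requires $m$ to reach a fixed power of $X$. For the same reason, the saving in Theorem \ref{mob} falls short of the density of the primes by the factor $C^d(\log N)^3$.

\end{document}
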